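\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unique continuation with lower order terms]{Unique continuation for elliptic equations with Stummel--Kato and form-bounded lower order terms in three dimensions}
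\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B60, 35J15, 35J10, 35Q40, 31B15.}

\begin{abstract}
We study solutions of $-\divv(A\nabla u+bu)-c\cdot\nabla u-du=0$ in a domain of $\R^3$, where $A$ is real, uniformly elliptic and Lipschitz. We prove a doubling inequality, and hence strong unique continuation, whenever $|b|^2$, $|c|^2$ and $|d|$ belong to the local Stummel--Kato class. More generally, if $|b|^2+|c|^2+|d|$ is locally form-bounded by the Laplacian with a small bound, then a non-trivial solution cannot vanish on a set of positive measure. This takes the theory for first order terms from Wolff's class $L^3$ to a class which requires no integrability beyond $L^2$. The results hold for systems with scalar principal part, and so for magnetic Schr\"odinger operators and for Dirac operators with potentials of small relative bound. The proof rests on a Carleman inequality whose weight is a logarithmic potential of the coefficients, obtained from a nonlinear fixed point equation. For such systems, we show that unique continuation fails in the Stummel--Kato class in every dimension $n\ge4$.
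\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns unique continuation for the equation
\begin{equation}\label{eq:L}
Lu=-\divv(A\nabla u+bu)-c\cdot\nabla u-du=0
\end{equation}
in a connected open set $\Omega\subset\R^3$. Throughout, $A$ is a real, locally Lipschitz, possibly non-symmetric matrix, and there are $0<\lambda\le\Lambda$ such that
\begin{equation}\label{eq:ell}
\lambda|\xi|^2\le A(x)\xi\cdot\xi,\qquad A(x)\xi\cdot\eta\le\Lambda|\xi||\eta|\qquad(x\in\Omega,\ \xi,\eta\in\R^3).
\end{equation}
The lower order coefficients enter only through $W=|b|+|c|+|d|^{1/2}$. We assume that every point of $\Omega$ lies in a ball $B\subset\Omega$ on which
\begin{equation}\label{eq:form}
\int W^2\psi^2\le\ve_0\int|\nabla\psi|^2\qquad\text{for all }\psi\in C_c^\infty(B),
\end{equation}
where $\ve_0>0$ depends only on $\lambda$ and $\Lambda$. In fact, we treat all $u\in W^{1,2}_\loc(\Omega;\R^m)$ which satisfy, in the sense of distributions,
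\begin{equation}\label{eq:ineq}
-\divv(A\nabla u)=f-\divv g,\qquad |f|\le W|\nabla u|+W^2|u|,\qquad |g|\le W|u|.
\end{equation}

Mourgoglou \cite{Mou} developed the De Giorgi/Nash/Moser theory, the Dirichlet problem and the Green's function for \eqref{eq:L} in two scale invariant settings, under suitable sign or Dini conditions; see also \cite{KSa,Sak}. In the first, $|b|^2$, $|c|^2$ and $|d|$ lie in the Stummel--Kato class $\KK_\loc$. In the second, the coefficients lie in critical Lorentz spaces. His weak Harnack inequality concerns non-negative solutions. Our objective is to control the vanishing of solutions of arbitrary sign in the same settings. Condition \eqref{eq:form} holds automatically, whatever the size of the norms, if $W^2\in\KK_\loc$ or if $W\in L^{3,q}_\loc$ with $q<\infty$. The Lipschitz condition on $A$ cannot be relaxed to H\"older continuity, by Pli\'s's example \cite{Pl}.

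We describe the results here and state them formally in the sections where they are proved. Let $u\not\equiv0$ satisfy \eqref{eq:ineq}. Our main result, Theorem \ref{thm:main}, says the following.
\begin{enumerate}
\item Under \eqref{eq:form}, the zero set of $u$ has Lebesgue measure zero.
\item Under \eqref{eq:form}, $u$ satisfies a doubling inequality, and so vanishes to at most finite order, at every point where the Newtonian potential of $W^2$ is locally finite. The remaining points form a set of capacity zero.
\item If $W^2\in\KK_\loc(\Omega)$, the doubling inequality holds at every point, uniformly on compact sets. In particular, strong unique continuation holds.
\end{enumerate}
No sign condition, Dini condition or differentiability is imposed on the lower order terms. Corollaries \ref{cor:L} and \ref{cor:phys} contain the applications to \eqref{eq:L} and to magnetic Schr\"odinger and Dirac operators. The restriction on the dimension is necessary: in Theorem \ref{thm:counter} we construct a non-zero, compactly supported solution of \eqref{eq:ineq} in $\R^4$ with $A=I$ and $W^2$ in the Stummel--Kato class. That solution is vector-valued, and we make no claim about scalar equations when $n\ge4$.

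We now recall the history of the problem. Unique continuation for Lipschitz $A$ and bounded lower order terms goes back to Aronszajn, Krzywicki and Szarski \cite{AKS}; see also H\"ormander \cite{Ho} and, for doubling inequalities, Garofalo and Lin \cite{GL}. For $-\Delta+V$ in $\R^n$, Jerison and Kenig \cite{JK} proved strong unique continuation when $V\in L^{n/2}_\loc$. Simon \cite{Sim} conjectured unique continuation for $V\in\KK_\loc$, and Sawyer \cite{Saw} proved this for $n\le3$. In $\R^3$ it was extended to potentials of small form bound by Chanillo and Sawyer \cite{CS} and by Kinzebulatov and Shartser \cite{KS}. The latter authors asked whether unique continuation holds whenever the operator is well defined. These three-dimensional results depend on a pointwise bound for the Taylor remainder of the Newtonian kernel, and they allow neither first order terms nor variable leading coefficients.

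First order terms are much harder, because the $L^p$--$L^q$ Carleman inequalities that would give the critical exponent $n$ are false. Such inequalities reach only the exponent $(3n-2)/2$; see Jerison \cite{Je} and Barcel\'o, Kenig, Ruiz and Sogge \cite{BKRS}. Wolff got past this barrier. He proved strong unique continuation for $|\Delta u|\le W|\nabla u|$ with $W\in L^n_\loc$ when $n\le4$ \cite{W1}, and weak unique continuation for Lipschitz $A$, $c\in L^n_\loc$ and $d\in L^{n/2}_\loc$ in all dimensions \cite{W2}. Koch and Tataru \cite{KT1} obtained strong unique continuation for Lipschitz $A$ under a summability condition on the $L^n$ norms of $b$ and $c$ over dyadic annuli. They also showed that $L^n$ cannot be replaced by $L^p$ with $p<n$ \cite{KT2}. Outside the Lebesgue scale, the results we know of require radial majorants or conditions on the magnetic field \cite{FGL,Ku}, or subcritical operator bounds \cite{Ga}. To our knowledge, even weak unique continuation for $\Delta u+c\cdot\nabla u=0$ in $\R^3$ with $|c|^2\in\KK_\loc$ was not known.

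Let us explain the method. We use only $L^2$ estimates, and we adapt the weight to $W$. A Carleman inequality with weight $e^{2\phi}$ controls $\int\kappa|\nabla u|^2e^{2\phi}$, where $\kappa$ is a lower bound for the trace of $\nabla^2\phi$ on two-dimensional planes containing $\nabla\phi$. To absorb the lower order terms, $\kappa$ must dominate the average of $W^2$ at the wavelength $1/|\nabla\phi|$. The function $\log|x-y|$ is subharmonic on every plane. If we smooth it at the wavelength and add multiples of it to a standard weight $\phi_0$, the required amount of convexity is produced by
\begin{equation}\label{eq:idea}
\phi(x)=\phi_0(x)+M\int\log|x-y|\;|\nabla\phi(y)|\,W(y)^2\,dy,
\end{equation}
with $M$ a large constant. The gradient of the kernel has size $|x-y|^{-1}$, which is the Newtonian kernel precisely when $n=3$. Thus \eqref{eq:form} makes \eqref{eq:idea} a contraction for the unknown $|\nabla\phi|$ in $L^2(W^2dx)$. The solution need not be comparable to $|\nabla\phi_0|$. The main point, Lemma \ref{lem:freq}, is that it never vanishes and changes slowly from one scale to the next. Below the wavelength we apply \eqref{eq:form} directly.

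\medskip
\noindent{\bf Related results:} In the plane, absorbing a coefficient into a subharmonic weight is a classical use of the Carleman--H\"ormander estimate for $\bar\partial$. Weights that depend on the solution or on the coefficients appear in \cite{W2,KT1}. Functions that are subharmonic on all planes are studied by Harvey and Lawson \cite{HL}. The commutator computation in Lemma \ref{lem:carl0} is the classical one, with its errors tracked pointwise. In $\R^3$, our theorem contains the weak unique continuation statements of \cite{JK,Saw,CS,KS,W2} for $W^{1,2}_\loc$ solutions. It does not contain the strong statements of \cite{JK,CS,KS,W1,KT1} at points where the potential of $W^2$ is infinite.

\section{Preliminaries}

We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Norms without a subscript are $L^2$ norms.

\subsection{Stummel--Kato and form-bounded coefficients}

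\begin{definition}
A function $V$ belongs to $\KK(\R^n)$, $n\ge3$, if
\[
\vartheta(V,r):=\sup_{x\in\R^n}\int_{B(x,r)}\frac{|V(y)|}{|x-y|^{n-2}}\,dy\longrightarrow0\qquad\text{as }r\to0.
\]
It belongs to $\KK_\loc(\Omega)$ if $V\mathbf 1_E\in\KK(\R^n)$ for every compact $E\subset\Omega$. We write $W\in\FF_\ve(\Omega)$ if $W\ge0$ and every point of $\Omega$ lies in a ball on which \eqref{eq:form} holds with the constant $\ve$.
\end{definition}

On a ball $B\subset\R^3$ of radius $r$, \eqref{eq:form} holds with the constant $C\vartheta(W^2\mathbf 1_B,r)$, and also with the constant $C\|W\|^2_{L^{3,\infty}(B)}$; see \cite[Section 2]{Mou}. Hence $W\in\FF_\ve(\Omega)$ for every $\ve>0$ if $W^2\in\KK_\loc(\Omega)$ or $W\in L^{3,q}_\loc(\Omega)$, $q<\infty$. The same holds for sums of such functions. For instance, $W(x)=|v(x_1)|$ satisfies $W^2\in\KK(\R^3)$ for every $v\in L^2(\R)$.

If $W\in\FF_\ve(\Omega)$, then $Wu\in L^2_\loc$ for $u\in W^{1,2}_\loc$. By density, \eqref{eq:ineq} can be tested against compactly supported $W^{1,2}$ functions.

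\begin{lemma}[\bf Caccioppoli inequality]\label{lem:cacc}
Suppose that \eqref{eq:form} holds on $B$ with $\ve_0$ small in terms of $\lambda$, and that $u$ satisfies \eqref{eq:ineq}. Then $\|\eta\nabla u\|+\|W\eta u\|\le C(\lambda,\Lambda)\|u\nabla\eta\|$ for $\eta\in C_c^\infty(B)$.
\end{lemma}

\begin{proof}
Put $X=\|\eta\nabla u\|$, $Y=\|u\nabla\eta\|$ and $Z=\|W\eta u\|$. Testing with $\eta^2u$ gives $\lambda X^2\le2\Lambda XY+Z^2+2Z(X+Y)$. Since $Z\le\sqrt{\ve_0}(X+Y)$, the terms containing $X$ can be absorbed.
\end{proof}

\subsection{Reduction to a cylinder}

Let $\CC$ be $\R^3\setminus\{0\}$ with the metric $|x|^{-2}dx^2$. With $t=t(x)=-\log|x|$, this is the cylinder $\R\times S^2$. The unit field $\ee=\nabla t$ is parallel, and $\CC_+=\{t>0\}$ is geodesically convex. On $\CC$, gradients, Hessians, inner products, balls and integrals refer to this metric, and $\dd(x,y)$ denotes the distance. The quantities $|x|$ and $|x-y|$ and the derivative $D$ remain Euclidean. A matrix $A(x)$ acts on $T_x\CC=\R^3$.

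\begin{definition}
A pair $(A,W)$ on $\CC_+$ is \emph{$\ve$-admissible} if $A$ is symmetric and Lipschitz with
\begin{equation}\label{eq:H1}
|A-I|+|\nabla A|\le\ve e^{-t},
\end{equation}
and the measure $d\mu=W^2\mathbf 1_{\CC_+}\,d\mathrm{vol}$ satisfies
\begin{equation}\label{eq:H2}
\mu(\CC_+)\le\ve,\qquad\int\psi^2\,d\mu\le\ve\int_\CC(|\nabla\psi|^2+\psi^2)\quad\text{for }\psi\in W^{1,2}(\CC).
\end{equation}
We put $\LL=-\divv A\nabla+\frac14$. We say that $(f,g)$ is \emph{subordinate} to $w$ if
\begin{equation}\label{eq:sub}
|f|\le W(|\nabla w|+|w|)+W^2|w|,\qquad|g|\le W|w|.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:I}
Under \eqref{eq:H2}, we have $\mu(B(x,r))\lesssim\ve r$ for $r\le1$. Moreover, the operator
\[
\mathcal Ih(x)=\int\big(1+\dd(x,y)^{-1}\big)h(y)\,d\mu(y)
\]
has norm $\lesssim\ve$ on $L^2(\mu)$.
\end{lemma}

\begin{proof}
For the first claim, take a bump function in \eqref{eq:H2}. For the second, give $W^{1,2}(\CC)$ the norm $(\int|\nabla\psi|^2+\frac14\psi^2)^{1/2}$. Its embedding $\iota$ into $L^2(\mu)$ satisfies $\|\iota\iota^*\|\le4\ve$. The kernel of $\iota\iota^*$ is the Green's function of $-\Delta+\frac14$ on $\CC$, namely $\sqrt{|x||y|}/(4\pi|x-y|)$. This is $\gtrsim\dd(x,y)^{-1}$ when $\dd(x,y)\le1$. Finally, the constant kernel $1$ has norm $\mu(\CC_+)$.
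\end{proof}

Let $A_s$ denote the symmetric part of $A$.

\begin{lemma}\label{lem:red}
For every $\ve>0$ there is $\ve_1=\ve_1(\ve,\lambda,\Lambda)>0$ with the following property. Let $W\in\FF_{\ve_1}(\Omega)$, let $u$ satisfy \eqref{eq:ineq}, and let $E\subset\Omega$ be compact. There is $r_E>0$, which remains valid if $W$ is decreased, such that whenever $x_0\in E$, $r_0\le r_E$ and
\begin{equation}\label{eq:smallpot}
\int_{B(x_0,r_0)}\frac{W(x)^2}{|x-x_0|}\,dx\le\ve_1,
\end{equation}
the function
\[
w(x)=|x|^{1/2}u(\Theta x),\qquad\Theta x=x_0+\tfrac12r_0\Lambda^{-1/2}A_s(x_0)^{1/2}x,
\]
solves $\LL w=f-\divv g$ in $\CC_+$ for some $\ve$-admissible pair and some $(f,g)$ subordinate to $w$.
\end{lemma}

\begin{proof}
Here $C$ depends only on $\lambda$ and $\Lambda$, while the constants in $O(\cdot)$ may also depend on the Lipschitz constant of $A$ near $E$. Take $r_E$ so small that the form bound holds on $B(x_0,2r_E)$ for all $x_0\in E$.

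The antisymmetric part of $A$ contributes a first order term with bounded coefficients, which we move into $f$. Then $u'=u\circ\Theta$ satisfies \eqref{eq:ineq} in $\{|x|<2\}$ with a symmetric matrix $A'$ and with $W'=Cr_0W\circ\Theta+O(r_0)$. We have $A'(0)=I$ and $|DA'|=O(r_0)$. Both the form bound of $W'$ and $\int W'^2|x|^{-1}dx$ are at most $C\ve_1+O(r_0^2)$.

For $\psi\in C_c^\infty(\CC_+)$, since $dx=|x|^3d\mathrm{vol}$ and $\divv\ee=0$,
\begin{align*}
\int A'Du'\cdot D(|x|^{-1/2}\psi)\,dx&=\int_\CC A'(\nabla w+\tfrac12w\ee)\cdot(\nabla\psi+\tfrac12\psi\ee)\\
&=\int_\CC A'\nabla w\cdot\nabla\psi+\big(\tfrac14+O(r_0e^{-t})\big)w\psi.
\end{align*}
The right-hand side of \eqref{eq:ineq} transforms in the same way. This gives \eqref{eq:sub} with $|x|^2W'^2+O(r_0e^{-t})$ in place of $W^2$. The mass of $|x|^2W'^2d\mathrm{vol}$ on $\CC_+$ equals $\int_{|x|<1}W'^2|x|^{-1}dx$. The second part of \eqref{eq:H2} follows from the form bound for $W'$ applied to $\eta|x|^{-1/2}\psi$, where $\eta$ is a cutoff between $\{|x|\le1\}$ and $\{|x|<2\}$. It remains to take $\ve_1$ and $r_E$ small.
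\end{proof}

\section{Construction of the weight}\label{sec:weight}

In Sections \ref{sec:weight} and \ref{sec:carl}, $(A,W)$ is an $\ve$-admissible pair. We use parameters $K\ge100$ and $M\ge1$, which will be fixed as absolute constants in Section \ref{sec:carl}. We always assume that $\ve$ is small in terms of $K$ and $M$, and that the Carleman parameter satisfies $\tau\ge\tau_0(K)$. \emph{Implicit constants are independent of $K$, $M$, $\ve$ and $\tau$.} The unperturbed weight is
\[
\phi_0=\tau\big(t+\tfrac12e^{-t}\big),\qquad\text{so that}\qquad\tfrac\tau2\le|\nabla\phi_0|\le\tau,\quad\nabla^2\phi_0=\tfrac\tau2e^{-t}\,\ee\otimes\ee\quad\text{on }\CC_+.
\]

\subsection{A kernel which is subharmonic on planes}

A \emph{frame} at $x$ is a pair $X=(X_1,X_2)$ of tangent vectors which is orthonormal for the inner product $A(x)^{-1}\xi\cdot\xi'$. We write
\[
\Tr_X\psi=\nabla^2\psi(X_1,X_1)+\nabla^2\psi(X_2,X_2).
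\]
Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac18]$ and $\chi=0$ on $[\frac14,\infty)$. For $\delta>0$ and $z\in\R^3$ put $[z]=(\delta^2+|z|^2)^{1/2}$. Let $G_\delta$ be the smooth radial function which vanishes for $|z|\ge\frac14$ and has gradient
\[
DG_\delta(z)=\chi(|z|)\left(\frac{1-(\delta/[z])^{1/2}}{|z|^2}+\frac{C_1}{[z]}\right)z.
\]
The absolute constant $C_1$ is chosen below. The first term is a smoothing of $D\log|z|$, and the second one compensates for the variation of the metric. Differentiating, we obtain
\begin{equation}\label{eq:G}
|D^jG_\delta|\lesssim(\min(\delta,1)+|z|)^{-j}\quad(j=1,2,3),\qquad|\delta\,\partial_\delta DG_\delta|\lesssim|z|^{-1}.
\end{equation}
For $y\in\CC_+$ define
\[
\Gamma_{y,\delta}(x)=G_\delta(z),\qquad z=A(y)^{-1/2}\,\frac{x-y}{|y|}.
\]
This function is supported in $B(y,\frac12)$, and $|z|\approx\dd(x,y)$ on $B(y,1)$.

\begin{lemma}\label{lem:kernel}
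There are absolute constants $C_1,C_2,c_1>0$ such that, for $\delta\le1$, for $x,y\in\CC_+$ with $\dd(x,y)<1$, and for every frame $X$ at $x$,
\[
\Tr_X\Gamma_{y,\delta}\ge c_1\big(\delta^{1/2}\rho^{-5/2}+\rho^{-1}\big)-C_2,\qquad\rho=\delta+\dd(x,y).
\]
\end{lemma}

\begin{proof}
For $|z|\ge\frac18$ the claim follows from \eqref{eq:G}, so let $|z|<\frac18$. Write $DG_\delta=\omega(s)z$, $s=|z|$. The function $\omega$ is decreasing, and the eigenvalues of $D^2G_\delta$ are $\omega$, $\omega$ and $\omega+s\omega'$. Hence the trace of $D^2G_\delta$ on any plane is at least
\[
2\omega+s\omega'=s^{-1}(s^2\omega)'\ge\tfrac12\delta^{1/2}[z]^{-5/2}+C_1[z]^{-1}.
\]
The vectors $Z_i=A(y)^{-1/2}X_i/|y|$ lie within $O(|z|)$ of a Euclidean orthonormal pair, by \eqref{eq:H1}. The Christoffel symbols are bounded in the coordinate $z$. Therefore $\Tr_X\Gamma_{y,\delta}$ differs from the trace of $D^2G_\delta$ on a plane by at most
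\[
C\big(|DG_\delta|+|z||D^2G_\delta|\big)\le C'\big([z]^{-1}+C_1\big),
\]
where $C'$ does not depend on $C_1$. Take $C_1=C'+1$.
\end{proof}

To compensate for the constant $C_2$ we add a convex function of $t$. Let $\zeta(s)=\log\cosh s$ and $C_3=16C_2+2$, and set
\[
\Psi_{y,\delta}(x)=\Gamma_{y,\delta}(x)+C_3\big(\zeta(t(x)-t(y))-\zeta(t(y))\big).
\]
Note that $|\zeta'|\le1$ and $|\zeta'''|\le2\zeta''$, and that
\begin{equation}\label{eq:zeta}
e^{-2\dd(x,y)}\le\zeta''(t(x)-t(y))\lesssim e^{-2\dd(x,y)}.
\end{equation}

\subsection{The fixed point}

Put $F(x,y,s)=s\nabla\Psi_{y,K/s}(x)$ for $s>0$, and $F(x,y,0)=0$. With $\dd=\dd(x,y)$, \eqref{eq:G} gives
\begin{equation}\label{eq:F}
|F|\lesssim s\big(1+\min(s,\dd^{-1})\big),\qquad|\partial_sF|\lesssim1+\dd^{-1},\qquad|\nabla_xF|\lesssim s(1+\dd^{-2}).
\end{equation}

\begin{lemma}\label{lem:freq}
There is a Borel function $N:\CC_+\to(0,\infty)$ such that
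\begin{equation}\label{eq:fix}
N(x)=\Big|\nabla\phi_0(x)+M\int F(x,y,N(y))\,d\mu(y)\Big|\qquad\text{for every }x\in\CC_+.
\end{equation}
Moreover, $\delta=K/N$ and $d\nu=MN\,d\mu$ have the following properties.
\begin{enumerate}[\rm(a)]
\item $\|N\|_{L^2(\mu)}\le2\sqrt\ve\,\tau$ and $\nu(\CC_+)\le2M\ve\tau$.
\item $\inf\delta>0$, $\delta\le1$, and $\tau\lesssim N^2/K$.
\item $\nu(B(x,r))\lesssim K(r/\delta(x))^{12/11}$ for $\delta(x)\le r\le1$.
\item $\delta(x)/\delta(y)\lesssim\big(1+\dd(x,y)/\delta(x)\big)^{1/5}$ for $\dd(x,y)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: existence.} Let $\mathcal TN$ denote the right-hand side of \eqref{eq:fix}. By \eqref{eq:F}, $|\mathcal TN-\mathcal TN'|\lesssim M\,\mathcal I|N-N'|$. By Lemma \ref{lem:I}, $\mathcal T$ is a $\frac12$-contraction of the cone of non-negative functions in $L^2(\mu)$. Its fixed point satisfies \eqref{eq:fix} $\mu$-a.e., and $\|N\|_{L^2(\mu)}\le2\|\nabla\phi_0\|_{L^2(\mu)}$. Together with the Cauchy--Schwarz inequality, this gives (a).

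\emph{Step 2: induction on scales.} Fix $x\in\CC_+$. For $j\ge0$ put $r_j=2^{-j}$, $B_j=B(x,r_j)$ and
\[
P_j(x')=\nabla\phi_0(x')+M\int_{\CC_+\setminus B_j}F(x',y,N(y))\,d\mu(y),\qquad N_j=N_j(x)=|P_j(x)|.
\]
We claim that, for an absolute constant $C_4$ and all $j\ge0$,
\begin{equation}\label{eq:ind}
\int_{B_j}N^2\,d\mu\le C_4\,\ve\,r_jN_j^2.
\end{equation}
By (a) and \eqref{eq:F}, $\tau/4\le N_0\le2\tau$. So \eqref{eq:ind} holds for $j=0$ if $C_4\ge64$.

If \eqref{eq:ind} holds for some $j$, then Lemma \ref{lem:I} and \eqref{eq:F} give
\begin{equation}\label{eq:mass}
\nu(B_j)\lesssim C_4^{1/2}M\ve\,r_jN_j,\qquad|N_{j+1}-N_j|\lesssim\nu(B_j)/r_j.
\end{equation}
For small $\ve$ it follows that
\begin{equation}\label{eq:slow}
\nu(B_j)\le r_jN_j,\qquad2^{-1/11}N_j\le N_{j+1}\le2^{1/11}N_j.
\end{equation}
Suppose now that \eqref{eq:ind} holds for all indices up to $j$, and let $x'\in B_{j+1}\cap\CC_+$. If $y\notin B_j$, every point of the geodesic from $x$ to $x'$ is at distance at least $\dd(x,y)/2$ from $y$. Hence, by the last bound in \eqref{eq:F} and by \eqref{eq:slow},
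\begin{equation}\label{eq:far}
|P_j(x')|\lesssim N_j+r_j\Big(\tau+\sum_{i<j}\frac{\nu(B_i)}{r_i^2}\Big)\lesssim\sum_{i\le j}2^{i-j}N_i\lesssim N_j,
\end{equation}
with constants independent of $C_4$. Thus $N\lesssim N_j+M\,\mathcal I(N\mathbf 1_{B_j})$ $\mu$-a.e.\ on $B_{j+1}$. By Lemma \ref{lem:I},
\[
\int_{B_{j+1}}N^2\,d\mu\le C\ve\,r_jN_j^2\,(1+M^2\ve^2C_4).
\]
This yields \eqref{eq:ind} for $j+1$, provided we fix $C_4$ large and then take $\ve$ small.

\emph{Step 3: the wavelength.} By \eqref{eq:slow}, the ratio of consecutive terms of the sequence $r_jN_j$ lies in $[2^{-12/11},2^{-10/11}]$. Also $r_0N_0>K$ if $\tau>4K$. Let $J=J(x)$ be the first index with $r_JN_J\le K$, so that $r_JN_J\approx K$. By \eqref{eq:F}, \eqref{eq:ind} and \eqref{eq:mass},
\[
M\int_{B_J}|F(x,y,N(y))|\,d\mu(y)\lesssim\nu(B_J)+M\int_{B_J}N^2\,d\mu\lesssim MK\ve\,N_J.
\]
For small $\ve$ the left-hand side is at most $N_J/2$. Hence the integral in \eqref{eq:fix} converges absolutely at \emph{every} $x\in\CC_+$, and $\mathcal TN(x)\approx N_J(x)>0$. We replace $N$ by $\mathcal TN$, which changes it only on a $\mu$-null set. Then \eqref{eq:fix} holds everywhere, $\delta(x)\approx r_{J(x)}$, and
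\begin{equation}\label{eq:power}
K\big(r_j/\delta(x)\big)^{10/11}\lesssim r_jN_j(x)\lesssim K\big(r_j/\delta(x)\big)^{12/11}\qquad(0\le j\le J(x)).
\end{equation}
The case $j=0$ gives (b) when $\tau/K$ is large. Property (c) follows from \eqref{eq:power} and \eqref{eq:slow}.

To prove (d), let $j$ be the largest index with $j\le J(x)$ and $y\in B_j$. Then $R:=r_j/\delta(x)\approx1+\dd(x,y)/\delta(x)$. We have $N_j(y)\lesssim N_j(x)$. This is clear for $j=0$. For $j\ge1$ we have $B(y,r_j)\subset B_{j-1}$, so that
\[
N_j(y)\lesssim|P_{j-1}(y)|+\nu(B_{j-1})/r_j\lesssim N_j(x)
\]
by \eqref{eq:far} and \eqref{eq:slow}. If $J(y)\le j$, then $\delta(y)\gtrsim r_j\gtrsim\delta(x)$. Otherwise we apply \eqref{eq:power} at both $y$ and $x$ and obtain $(r_j/\delta(y))^{10/11}\lesssim R^{12/11}$. This says that $\delta(x)/\delta(y)\lesssim R^{1/5}$.
\end{proof}

\subsection{Properties of the weight}

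We define
\[
\phi(x)=\phi_0(x)+\int\Psi_{y,\delta(y)}(x)\,d\nu(y).
\]
Since $\nu$ is finite and $\inf\delta>0$, the function $\phi$ is smooth on $\CC_+$. By \eqref{eq:fix},
\[
|\nabla\phi|=N\ge K.
\]

\begin{theorem}[\bf The adapted weight]\label{thm:weight}
There is a positive, locally Lipschitz function $\kappa$ on $\CC_+$ with the following properties.
\begin{enumerate}[\rm(W1)]
\item $\Tr_X\phi\ge\kappa$ for every frame $X$ with $X_1$ parallel to $A\nabla\phi$.
\item We have
\[
|\nabla^2\phi|^2\lesssim\frac{\kappa N^2}K,\qquad|\nabla^2\phi|+|\nabla^3\phi|+|\nabla\kappa|\lesssim\frac{\kappa N}K,\qquad|\nabla A|\,N\lesssim\frac\kappa K.
\]
Consequently $\kappa\lesssim|\nabla^2\phi|\lesssim N^2/K$, and $1/N$ has Lipschitz constant $\lesssim1/K$.
\item $\kappa(x)\gtrsim MK^{-2}N(x)^3\mu\big(B(x,20/N(x))\big)$ and $\kappa(x)\gtrsim\mu(B(x,1))$.
\item If $s=t(x)-t(x')\ge0$, then $\frac\tau4(s-1)\le\phi(x)-\phi(x')\le2\tau(s+1)$.
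\end{enumerate}
\end{theorem}

\begin{proof}
Write $\dd=\dd(x,y)$ and $\rho=\delta(y)+\dd$. With a small absolute constant $c_0$, put
\[
\kappa(x)=c_0\Big(\tau e^{-t(x)}+\int\big(\delta(y)^{1/2}\rho^{-5/2}+\rho^{-1}+1\big)e^{-2\dd}\,d\nu(y)\Big).
\]
Then $\kappa\approx c_0(\tau e^{-t}+\Xi+U+\Sigma)$, where
\[
\Xi=\int_{\dd<1}\delta(y)^{1/2}\rho^{-5/2}\,d\nu,\qquad U=\int_{\dd<1}\rho^{-1}\,d\nu,\qquad\Sigma=\int e^{-2\dd}\,d\nu.
\]
By \eqref{eq:G} and Lemma \ref{lem:freq}(a),
\begin{equation}\label{eq:tilt}
|\nabla\phi-\nabla\phi_0|\lesssim U+M\ve\tau,\qquad\Sigma\le2M\ve\tau.
\end{equation}

(W1). We have $\nu(B(x,1))\le8\Sigma$ and $\nabla^2t=0$. So Lemma \ref{lem:kernel} and \eqref{eq:zeta} give
\[
\Tr_X\phi\ge c_1(\Xi+U)-8C_2\Sigma+(X_1\cdot\ee)^2\big(\tfrac\tau2e^{-t}+C_3\Sigma\big).
\]
Let $c_2$ be a small absolute constant. If $U\le c_2\tau$, then $(X_1\cdot\ee)^2\ge\frac12$ by \eqref{eq:tilt} and \eqref{eq:H1}, and the choice of $C_3$ gives (W1). If $U>c_2\tau$, then $8C_2\Sigma\le c_1U/2$ and $\tau e^{-t}+\Sigma\lesssim U$, and (W1) follows again. This fixes $c_0$.

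(W2). By Lemma \ref{lem:freq}(d), $\rho\gtrsim\delta(x)+\dd$ for all $y$, and $\delta(x)^2\lesssim\delta(y)\rho$ when $\dd<1$. The first inequality gives $|\nabla\kappa|\lesssim\kappa/\delta(x)$. The second gives $\int_{\dd<1}\rho^{-3}d\nu\lesssim\Xi/\delta(x)$. By \eqref{eq:G} and \eqref{eq:zeta},
\[
|\nabla^j\phi|\lesssim\tau e^{-t}+\Sigma+\int_{\dd<1}\rho^{-j}\,d\nu\qquad(j=2,3).
\]
Since $\rho\le2$ in this integral and $1\le1/\delta(x)=N(x)/K$, the second estimate of (W2) follows.

For the first estimate, Lemma \ref{lem:freq}(b) gives $(\tau e^{-t}+\Sigma)^2\lesssim\kappa\tau\lesssim\kappa N^2/K$. Next we use the Cauchy--Schwarz inequality, split into the regions $\delta(x)+\dd\approx2^l\delta(x)$, and apply (c) and (d) of Lemma \ref{lem:freq}:
\begin{align*}
\Big(\int_{\dd<1}\rho^{-2}\,d\nu\Big)^2&\le\Xi\int_{\dd<1}\delta(y)^{-1/2}\rho^{-3/2}\,d\nu\\
&\lesssim\Xi\,\frac K{\delta(x)^2}\sum_{l\ge0}2^{l(\frac1{10}-\frac32+\frac{12}{11})}\lesssim\frac{\kappa N^2}K.
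\end{align*}
The third estimate holds because $|\nabla A|N\lesssim\ve e^{-t}(\tau+U)\lesssim\ve\kappa$. By (W1) we have $\kappa\lesssim|\nabla^2\phi|$, and then the first estimate gives $|\nabla^2\phi|\lesssim N^2/K$.

(W3). On $B(x,20/N(x))$ we have $N(y)\approx N(x)$, by Lemma \ref{lem:freq}(d) applied to $(x,y)$ and the Lipschitz bound for $1/N$. Hence $\rho\approx\delta(y)\approx K/N(x)$ there, and the first bound follows from $\kappa\gtrsim\Xi$. The second follows from $\kappa\gtrsim\Sigma$ and $\nu\ge\mu$.

(W4). We have $|\Gamma_{y,\delta}(x)|\lesssim\log(2/\dd)\mathbf 1_{\{\dd<1\}}$. Lemma \ref{lem:I} gives $\int_{\dd<1}\log^2(2/\dd)\,d\mu\lesssim\ve$. Hence, by Lemma \ref{lem:freq}(a),
\[
\int|\Gamma_{y,\delta(y)}(x)|\,d\nu(y)\lesssim M\ve\tau,
\]
and the left-hand side is at most $\tau/8$. The rest of $\phi$ is a function of $t$ whose derivative lies between $\tau/4$ and $2\tau$.
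\end{proof}

\section{Carleman inequalities}\label{sec:carl}

We keep $\phi$, $N$ and $\kappa$ from Theorem \ref{thm:weight}, and write
\[
\QQ(w)=\int\kappa\big(|\nabla w|^2+N^2|w|^2\big)e^{2\phi}.
\]

\subsection{The principal part}

\begin{lemma}\label{lem:carl0}
If $K$ is a sufficiently large absolute constant, then $\QQ(w)\lesssim\|e^\phi\LL w\|^2$ for every $w\in W^{2,2}$ with compact support in $\CC_+$.
\end{lemma}

\begin{proof}
We may assume that $w$ is smooth and scalar. Put $v=e^\phi w$, $\gamma=K^{-1/2}$ and
\[
\QQ_0=\int\kappa(|\nabla v|^2+N^2v^2)\approx\QQ(w).
\]
Let $H=\nabla^2\phi$, $Y=A\nabla\phi$ and $a=Y\cdot\nabla\phi\approx N^2$, and define
\[
\beta=\frac{H(Y,Y)}a-\frac\kappa2,\qquad\sigma=\tr(AH)+2\beta.
\]
By (W2),
\begin{equation}\label{eq:errs}
|\beta|+|\sigma|\lesssim|H|,\qquad|\nabla\sigma|\lesssim\gamma^2\kappa N,\qquad\divv Y=\tr(AH)+O(\gamma^2\kappa).
\end{equation}
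We have $-e^\phi\LL w=\mathsf Sv+\mathsf Tv+(\sigma-\divv Y)v$, where
\[
\mathsf Sv=\divv(A\nabla v)+(a-\tfrac14)v,\qquad\mathsf Tv=-2Y\cdot\nabla v-\sigma v.
\]
Since $|\sigma-\divv Y|^2\lesssim|H|^2\lesssim\gamma^2\kappa N^2$, it follows that
\begin{equation}\label{eq:ST}
\|\mathsf Tv\|^2+2\langle\mathsf Sv,\mathsf Tv\rangle\le2\|e^\phi\LL w\|^2+C\gamma^2\QQ_0.
\end{equation}

Integration by parts gives three identities:
\begin{align*}
-2\int\divv(A\nabla v)\,Y\cdot\nabla v&=\int2H(A\nabla v,A\nabla v)-\tr(AH)\,A\nabla v\cdot\nabla v+O\big(|\nabla A|N|\nabla v|^2\big),\\
-\int\divv(A\nabla v)\,\sigma v&=\int\sigma A\nabla v\cdot\nabla v+v\,A\nabla v\cdot\nabla\sigma,\\
\int(a-\tfrac14)v\,\mathsf Tv&=\int\big[Y\cdot\nabla a+(a-\tfrac14)(\divv Y-\sigma)\big]v^2.
\end{align*}
Now $Y\cdot\nabla a=2H(Y,Y)+O(|\nabla A|N^3)$ and $2H(Y,Y)-2\beta a=\kappa a$. Also $|\beta|\lesssim\gamma^2\kappa N^2$. Adding the identities and using \eqref{eq:errs} and (W2), we obtain
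\[
\langle\mathsf Sv,\mathsf Tv\rangle=\int\kappa\big(A\nabla v\cdot\nabla v+av^2\big)+2\int\mathcal B(A\nabla v,A\nabla v)+O(\gamma^2\QQ_0),
\]
where $\mathcal B(\xi,\xi)=H(\xi,\xi)+(\beta-\kappa/2)A^{-1}\xi\cdot\xi$.

By (W1), $\mathcal B(\xi,\xi)\ge0$ whenever $A^{-1}\xi\cdot Y=0$. This applies to $\xi=A\nabla v-a^{-1}(Y\cdot\nabla v)Y$. Since $|\mathcal B|\lesssim|H|$ and $|Y\cdot\nabla v|\lesssim|\mathsf Tv|+|H||v|$, we get
\[
\mathcal B(A\nabla v,A\nabla v)\ge-C\frac{|H|}N|\nabla v|\,|Y\cdot\nabla v|\ge-C\gamma\sqrt\kappa\,|\nabla v|\big(|\mathsf Tv|+\sqrt\kappa\,N|v|\big).
\]
Therefore $\langle\mathsf Sv,\mathsf Tv\rangle\ge\frac12\QQ_0-C\gamma(\QQ_0+\|\mathsf Tv\|^2)$. For small $\gamma$, the lemma follows from \eqref{eq:ST}.
\end{proof}

We now fix $K$ so that Lemma \ref{lem:carl0} holds and $1/N$ has Lipschitz constant at most $1/100$.

\subsection{The lower order terms}

\begin{theorem}[\bf Carleman inequality]\label{thm:carl}
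There are absolute constants $M,\ve,\tau_0$ with the following property. Let $(A,W)$ be $\ve$-admissible and let $\tau\ge\tau_0$. Suppose that $w\in W^{1,2}(\CC;\R^m)$ has compact support in $\{t>1\}$ and that
\[
\LL w=f-\divv g+h,
\]
where $(f,g)$ is subordinate to $w$ and $h\in L^2$. Then $\QQ(w)\lesssim\|e^\phi h\|^2$.
\end{theorem}

\begin{proof}
By Vitali's lemma, $\{t\ge1\}$ is covered by balls $B_i=B(x_i,r_i)$ with $t(x_i)\ge1$ and $r_i=1/N(x_i)$, such that the balls $\frac15B_i$ are disjoint. On $10B_i$ we have $0.9\le(r_iN)^{-1}\le1.1$ and $|\phi-\phi(x_i)|\lesssim1$. The balls $10B_i$ have bounded overlap. By (W3),
\begin{equation}\label{eq:dom}
r_i^{-3}\mu(3B_i)\lesssim K^2M^{-1}\kappa\qquad\text{on }10B_i.
\end{equation}
Write $j\sim i$ if $2B_j\cap3B_i\ne\emptyset$. Then $3B_j\subset10B_i$. Choose $\chi_i\in C_c^\infty(2B_i)$ with $|\nabla^l\chi_i|\lesssim r_i^{-l}$ for $l\le2$, and with $\sum\chi_i=1$ on $\{t\ge1\}$.

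Let $w_i$ solve $\LL w_i=0$ in $3B_i$ with $v_i:=w-w_i\in W_0^{1,2}(3B_i)$. Put
\[
\widetilde w=\sum_i\chi_iw_i,\qquad v=w-\widetilde w=\sum_i\chi_iv_i,\qquad\mathcal E=\sum_ie^{2\phi(x_i)}r_i^{-2}\|\nabla v_i\|^2.
\]
These sums are finite. As $A$ is Lipschitz, $\widetilde w\in W^{2,2}$ by \cite[Theorem 8.8]{GT}. Since $\sum_i[\LL,\chi_i]w=0$, we have
\[
\LL\widetilde w=-\sum_i[\LL,\chi_i]v_i=\sum_i\big(2A\nabla\chi_i\cdot\nabla v_i+v_i\divv(A\nabla\chi_i)\big).
\]
Poincar\'e's inequality gives $\|e^\phi\LL\widetilde w\|^2\lesssim\mathcal E$. It also gives $\QQ(v)\lesssim\mathcal E$, because $\kappa\lesssim N^2$. By Lemma \ref{lem:carl0},
\begin{equation}\label{eq:QE}
\QQ(w)\lesssim\mathcal E.
\end{equation}

It remains to estimate $\mathcal E$. The energy estimate gives $\|w_j\|_{L^2(3B_j)}\lesssim\|w\|_{L^2(3B_j)}+r_j\|\nabla w\|_{L^2(3B_j)}$. By the interior estimates for $w_j$ and $\nabla w_j$ \cite[Theorems 8.17 and 8.32]{GT},
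\begin{equation}\label{eq:Si}
S_i^2:=\sup_{3B_i}\big(|\nabla\widetilde w|+r_i^{-1}|\widetilde w|\big)^2\lesssim r_i^{-3}\int_{10B_i}\big(|\nabla w|^2+N^2|w|^2\big).
\end{equation}
Put $V_i=\sum_{j\sim i}\|\nabla v_j\|$. By Poincar\'e's inequality and \eqref{eq:H2},
\[
\|v\|_{W^{1,2}(3B_i)}\lesssim V_i,\qquad\|Ww\|_{L^2(3B_i)}\lesssim r_iS_i\,\mu(3B_i)^{1/2}+\sqrt\ve\,V_i.
\]
Let $\psi\in W_0^{1,2}(3B_i;\R^m)$ with $\|\nabla\psi\|=1$. Then $\|\psi\|\lesssim r_i$ and $\|W\psi\|\lesssim\sqrt\ve$. Writing $w=\widetilde w+v$ in \eqref{eq:sub}, we obtain
\begin{align*}
\int|f||\psi|+|g||\nabla\psi|&\lesssim S_i\,\mu(3B_i)^{1/2}\|\psi\|+\|v\|_{W^{1,2}(3B_i)}\|W\psi\|+\|Ww\|_{L^2(3B_i)}\big(\|W\psi\|+1\big)\\
&\lesssim r_iS_i\,\mu(3B_i)^{1/2}+\sqrt\ve\,V_i.
\end{align*}
Since $\LL v_i=\LL w$ in $3B_i$, testing with $v_i$ gives
\[
r_i^{-2}\|\nabla v_i\|^2\lesssim S_i^2\,\mu(3B_i)+\ve\,r_i^{-2}V_i^2+\|h\|^2_{L^2(3B_i)}.
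\]
We multiply by $e^{2\phi(x_i)}$ and sum over $i$. By \eqref{eq:dom} and \eqref{eq:Si},
\[
\mathcal E\lesssim K^2M^{-1}\QQ(w)+\ve\,\mathcal E+\|e^\phi h\|^2.
\]
Fix $M$ as a large multiple of $K^2$, and then fix $\ve$ small. By \eqref{eq:QE}, the first two terms on the right can be absorbed.
\end{proof}

\section{Doubling inequality and unique continuation}

\subsection{The main theorem}

\begin{theorem}[\bf Unique continuation]\label{thm:main}
There is $\ve_0=\ve_0(\lambda,\Lambda)>0$ with the following property. Let $\Omega\subset\R^3$ be open and connected, let $A$ be locally Lipschitz and satisfy \eqref{eq:ell}, and let $W\in\FF_{\ve_0}(\Omega)$. Suppose that $u\in W^{1,2}_\loc(\Omega;\R^m)$ satisfies \eqref{eq:ineq} and $u\not\equiv0$.
\begin{enumerate}[\rm(i)]
\item The set $\{u=0\}$ has Lebesgue measure zero.
\item If $W(x)^2/|x-x_0|$ is integrable near $x_0\in\Omega$, there are $C_u,r_u>0$ such that
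\begin{equation}\label{eq:doubling}
0<\int_{B(x_0,2r)}|u|^2\le C_u\int_{B(x_0,r)}|u|^2\qquad\text{for }0<r\le r_u.
\end{equation}
In particular, $u$ does not vanish to infinite order at $x_0$.
\item If $W^2\in\KK_\loc(\Omega)$, then \eqref{eq:doubling} holds at every $x_0\in\Omega$, with $C_u$ and $r_u$ uniform on compact subsets of $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ve$ be the absolute constant of Theorem \ref{thm:carl}. Let $\ve_1$ be given by Lemma \ref{lem:red} for $\ve/2$. We take $\ve_0\le\ve_1$.

\emph{Step 1: an inequality on the cylinder.} Suppose that \eqref{eq:smallpot} holds. Let $w$ and $(A,W)$ be the function and the pair on $\CC_+$ given by Lemma \ref{lem:red}, and put $I(s,s')=\int_{s<t<s'}|w|^2$. The proof of Lemma \ref{lem:cacc}, with \eqref{eq:H2} in place of \eqref{eq:form}, gives
\begin{equation}\label{eq:cacc2}
\int_{s<t<s+1}\big(|\nabla w|^2+W^2|w|^2\big)\lesssim I(s-1,s+2)\qquad(s\ge2).
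\end{equation}
Fix $T\ge20$, and add $\frac\ve{100}(e^{-t}+e^{-|t-T|})$ to $W^2$. The new pair is $\ve$-admissible. For $\tau\ge\tau_0$, let $\phi$ and $\kappa$ be associated with it. By (W3), $\kappa\gtrsim e^{-t}+e^{-|t-T|}$.

Let $\eta=\eta(t)$ be a cutoff supported in $[2,T+2]$ and equal to $1$ on $[3,T+1]$, with bounded first and second derivatives. Then
\[
\LL(\eta w)=\eta f-\divv(\eta g)+g\cdot\nabla\eta-2A\nabla\eta\cdot\nabla w-w\divv(A\nabla\eta).
\]
Here $|\eta f|\le W(|\nabla(\eta w)|+|\eta w|)+W^2|\eta w|+W|\nabla\eta||w|$. So we can write $\LL(\eta w)=f'-\divv g'+h$, where $(f',g')$ is subordinate to $\eta w$. The function $h$ is supported in $\{2\le t\le3\}\cup\{T+1\le t\le T+2\}$ and satisfies $|h|\lesssim|\nabla w|+(1+W)|w|$.

Put $\phi_1=\max_{2\le t\le3}\phi$ and $\phi_2=\min_{T-1\le t\le T}\phi$. By (W4), $\phi\ge\phi_1+\tau$ for $t\ge8$, and $\phi\le\phi_2+8\tau$ for $T+1\le t\le T+2$. Theorem \ref{thm:carl} and \eqref{eq:cacc2} now give
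\begin{equation}\label{eq:key}
e^{2\tau}\int_{8<t<T}e^{-t}|w|^2+D\,I(T-1,T)\le C\,I(1,4)+CDe^{16\tau}I(T,T+3),
\end{equation}
where $D=e^{2(\phi_2-\phi_1)}>0$ and $C$ is absolute.

\emph{Step 2: $u$ does not vanish on any ball.} Let $E\subset\Omega$ be compact, and suppose that $u=0$ on $B(x_0,s)$ with $x_0\in E$. We may replace $W$ by $0$ on this ball. Put $r_0=4e^8(\Lambda/\lambda)^{1/2}s$, and assume that $r_0\le r_E$. Taking a bump function in \eqref{eq:form}, we see that
\[
\int_{B(x_0,r_0)}\frac{W^2}{|x-x_0|}\,dx\le\frac1s\int_{B(x_0,r_0)}W^2\,dx\le C\ve_0\,\frac{r_0}s\le\ve_1,
\]
if $\ve_0$ is small in terms of $\lambda$ and $\Lambda$. So \eqref{eq:key} applies, and its last term vanishes for large $T$. Letting $\tau\to\infty$, we find that $w=0$ for $t>8$. By the choice of $r_0$, this means that $u=0$ on $B(x_0,2s)$.

By iteration, if $u$ vanishes near $x_0\in E$, then it vanishes on a ball around $x_0$ whose radius depends on $E$ but not on $x_0$. Thus the set of points near which $u$ vanishes is both open and closed in $\Omega$. Since $u\not\equiv0$, it is empty.

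\emph{Step 3: proof of \textup{(ii)} and \textup{(iii)}.} Under the hypothesis of (ii), \eqref{eq:smallpot} holds for small $r_0$. By Step 2, $I(8,9)>0$. Choose $\tau\ge\tau_0$ so that $e^{2\tau-9}I(8,9)\ge C\,I(1,4)$; this choice does not depend on $T$. Then \eqref{eq:key} gives
\[
I(T-1,T)\le Ce^{16\tau}I(T,T+3)\qquad\text{for all }T\ge20.
\]
Since $I(s,s')=\int_{e^{-s'}<|x|<e^{-s}}|u(\Theta x)|^2|x|^{-2}dx$, we obtain
\[
\int_{|x|<er}|u\circ\Theta|^2\le C'e^{16\tau}\int_{|x|<r}|u\circ\Theta|^2\qquad(r\le e^{-20}).
\]
The eccentricity of $\Theta$ is bounded in terms of $\Lambda/\lambda$, so finitely many applications of this inequality give \eqref{eq:doubling}. Iterating \eqref{eq:doubling}, we bound $\int_{B(x_0,r)}|u|^2$ from below by a constant times a power of $r$.

If $W^2\in\KK_\loc(\Omega)$, the same $r_0$ works for all $x_0$ in a compact set $E$. The quantities $I(1,4)$ and $I(8,9)$ are continuous and positive functions of $x_0\in E$. Hence the same $\tau$ works too, which proves (iii).

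\emph{Step 4: proof of \textup{(i)}.} We argue as in \cite{FG}. By Fubini's theorem, the hypothesis of (ii) holds at almost every point. If $Z=\{u=0\}$ has positive measure, we can therefore choose a density point $x_0$ of $Z$ at which \eqref{eq:doubling} holds. Write $B_r=B(x_0,r)$. The inequalities of H\"older and Sobolev, together with Lemma \ref{lem:cacc}, give
\[
\int_{B_r}|u|^2\le|B_r\setminus Z|^{2/3}\|u\|^2_{L^6(B_r)}\le C\Big(\frac{|B_r\setminus Z|}{r^3}\Big)^{2/3}\int_{B_{2r}}|u|^2.
\]
As $r\to0$, this contradicts \eqref{eq:doubling}.
\end{proof}

The Newtonian potential of an integrable function is finite outside a polar set. So the points not covered by (ii) form a set of capacity zero.

\subsection{Applications}

\begin{corollary}\label{cor:L}
Let $\Omega$ and $A$ be as in Theorem \ref{thm:main}. Let $u\in W^{1,2}_\loc(\Omega)$ be a non-trivial weak solution of \eqref{eq:L}, where $b$, $c$ and $d$ may be complex.
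\begin{enumerate}[\rm(a)]
\item If $|b|^2,|c|^2,|d|\in\KK_\loc(\Omega)$, then $|u|^2dx$ is locally a doubling measure, and $u$ has no zero of infinite order.
\item If $b,c\in L^{3,q}_\loc(\Omega)$ and $d\in L^{3/2,q}_\loc(\Omega)$ for some $q<\infty$, then $u\ne0$ almost everywhere. The same is true for $q=\infty$ if the norms are locally small in terms of $\lambda$ and $\Lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $f=c\cdot\nabla u+du$, $g=-bu$ and $W=|b|+|c|+|d|^{1/2}$.
\end{proof}

\begin{corollary}\label{cor:phys}
There is an absolute constant $\alpha>0$ with the following property. Suppose that, for some $C_0$,
\begin{equation}\label{eq:KR}
\|W\psi\|\le\alpha\|\nabla\psi\|+C_0\|\psi\|\qquad\text{for all }\psi\in C_c^\infty(\R^3).
\end{equation}
Let $\Omega\subset\R^3$ be open and connected. Let $u\in W^{1,2}_\loc(\Omega)$ be a non-trivial weak solution, with values in $\mathbb C$ or $\mathbb C^4$ respectively, of either
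\begin{enumerate}[\rm(a)]
\item the magnetic Schr\"odinger equation $(-i\nabla-\mathbf a)^2u+Vu=Eu$, where $|\mathbf a|^2+|V|\le W^2$, or
\item the Dirac equation $-i\sum_j\alpha_j\partial_ju+Vu=Eu$, where $V$ is a matrix with $|V|\le W$.
\end{enumerate}
Then $u\ne0$ almost everywhere. If $W^2\in\KK_\loc$, then $u$ has no zero of infinite order.
\end{corollary}

\begin{proof}
By Poincar\'e's inequality, $2(W+|E|+1)\in\FF_{16\alpha^2}(\R^3)$. In case (a), the equation reads
\[
-\Delta u=-i\,\mathbf a\cdot\nabla u-(|\mathbf a|^2+V-E)u-\divv(i\,\mathbf au).
\]
In case (b), we apply the free Dirac operator to the equation and get $-\Delta u=-\divv g$ with $g_j=i\alpha_j(E-V)u$. In both cases \eqref{eq:ineq} holds with $2(W+|E|+1)$ in place of $W$.
\end{proof}

Condition \eqref{eq:KR} with $\alpha<1$ is the usual hypothesis under which these operators are defined, through the KLMN theorem in case (a) and the Kato--Rellich theorem in case (b). Thus, up to the value of $\alpha$, unique continuation in $\R^3$ requires nothing more than this hypothesis.

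\section{A counterexample in higher dimensions}

We glue together local solutions of rapidly increasing frequency, in the tradition of \cite{Pl,KT2}. Each piece is harmonic away from a line, and its singularity on that line is covered by a beam of Knapp type. The notation of this section is independent of that of the previous ones.

\begin{theorem}\label{thm:counter}
There are $m\in\mathbb N$, a non-zero $u\in C_c^\infty(\R^4;\mathbb C^m)$ and $W\ge0$ with $W^2\in\KK(\R^4)$ such that
\[
|\Delta u|\le W|\nabla u|+W^2|u|.
\]
Consequently, the analogue of Theorem \ref{thm:main} is false in every dimension $n\ge4$.
\end{theorem}

\begin{proof}
In the unit ball put $N(x)=\exp(1/(1-|x|))$. Let $\Phi$ be the radial function with $\Phi(0)=0$ and $\partial_r\Phi=-N$. Near the unit sphere,
\[
|\nabla N|+|\nabla^2\Phi|\lesssim N\log^2N,\qquad-\Phi\gtrsim N/\log^2N.
\]
Let $R<1$ be close to $1$. Choose points $x_j$ in the shell $\mathcal S=\{R\le|x|<1\}$, and balls $B_j=B(x_j,s_j)$ with $s_j=N(x_j)^{-1/4}$, such that the balls $\frac1{100}B_j$ cover $\mathcal S$ and the balls $\frac1{500}B_j$ are disjoint. On $2B_j$ we have $N/N(x_j)=1+o(1)$ as $N(x_j)\to\infty$. Each $2B_j$ meets boundedly many of the others, so the $B_j$ split into finitely many families of pairwise disjoint balls.

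\emph{The local pieces.} Fix $j$, and write
\[
N=N(x_j),\qquad s=s_j,\qquad D=N^{3/5},\qquad L=N^{1/10}.
\]
Use orthonormal coordinates $(t,y)\in\R\times\R^3$ centered at $x_j$, with the $t$-axis in the direction of $\nabla\Phi(x_j)$. Then $\Phi=\Phi(x_j)+Nt+o(D)$ on $B_j$. Let
\[
F(z)=\exp\big(\Phi(x_j)+Nz+D(2iz/s-z^2/s^2)\big).
\]
For $x=(t,y)\in B_j$ and $z=t+i|y|$ we have
\begin{equation}\label{eq:amp}
-3D\,\frac{|z|}s-o(D)\le\log|F(z)|-\Phi(x)\le-D\,\frac{|z|^2}{s^2}+o(D).
\end{equation}
Since $D/s\le N/L$, we also have $F'/F=N(1+O(1/L))$ and $F''/F=N^2(1+O(1/L))$ for $|z|\le s$.

Let $\eta$ be smooth, with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Let $\chi:\R^3\to[0,1]$ be smooth, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. Put
\[
h=\eta(N|y|)\frac{F(t+i|y|)}{N|y|},\qquad k=L\,F(t)e^{iNy_1}\chi(Z)^{16},\qquad Z=\Big(\frac{Ny_1}L,\frac{Ny_2}{\sqrt L},\frac{Ny_3}{\sqrt L}\Big).
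\]
The function $h$ is harmonic where $N|y|\ge2$. So both $h$ and $k$ are harmonic in $B_j$ outside the tube $\mathcal T_j=B_j\cap\{|Z|\le1\}$. In $\mathcal T_j$ we have $N|y|\le L$ and $|F(t+i|y|)|\approx|F(t)|$. Also $\chi(Z)=1$ where $N|y|\le2$. Therefore, in $\mathcal T_j$,
\begin{align*}
|\Delta h|+|\Delta k|&\lesssim N^2|F(t)|\,\chi^{14},\\
|\partial_th|+|\partial_tk|&\gtrsim N|F(t)|\big(L\chi^{16}+L^{-1}\big)\ge N|F(t)|\,L^{3/4}\chi^{14}.
\end{align*}
It follows that $|\Delta(h,k)|\lesssim W_j|\nabla(h,k)|$ in $B_j$, where $W_j=NL^{-3/4}\mathbf 1_{\mathcal T_j}$.

\emph{Gluing.} Let $\theta_j\in C_c^\infty(B_j)$ be a standard cutoff equal to $1$ on $\frac12B_j$, and put $u_j=\theta_j\,(h,k)$. For each of the finitely many families, let the sum of the corresponding $u_j$ be a pair of components of $u$. As a last component, take a function $u_0$ that is smooth, compactly supported in the unit ball, and equal to $1$ on $\{|x|\le R\}$.

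By \eqref{eq:amp}, $|u_j|\ge e^{\Phi-3D/100-o(D)}$ on $\frac1{100}B_j$, while $|\Delta u_j|\le e^{\Phi-D/4+o(D)}$ outside $\frac12B_j$. Hence $u$ has no zeros in the open unit ball, and the errors caused by the cutoffs $\theta_j$ are at most $|u|$ on $\mathcal S$. On the compact set $\supp u_0$ we have $|\Delta u|\le C|u|$ by continuity. Thus the inequality of the theorem holds in the unit ball with
\[
W=C\Big(\sum_jW_j+\mathbf 1_{\{|x|<1\}}\Big).
\]
Every derivative of $u$ is bounded by $e^{\Phi/2}$ near the unit sphere, so $u$ extends smoothly by zero.

\emph{The Stummel--Kato condition.} The cross-section of $\mathcal T_j$ lies in a box whose sides are comparable to $L/N$, $\sqrt L/N$ and $\sqrt L/N$. Integrating first in $t$, we find
\[
\sup_x\int\frac{W_j(x')^2}{|x-x'|^2}\,dx'\lesssim L^{-1/2}\log L,\qquad\int W_j^2\lesssim L^{1/2}N^{-1}s\le s^4.
\]
Fix $x$ and $r$, and consider $\sum_j\int_{B(x,r)}W_j^2|x-x'|^{-2}dx'$. There are boundedly many $j$ with $x\in2B_j$. Each contributes at most $C\min(L^{-1/2}\log L,\,N^2r^2)$, which tends to $0$ with $r$, uniformly in $j$. Any other $B_j$ that meets $B(x,r)$ is contained in $B(x,3r)$ and contributes at most $C\int_{B_j}|x-x'|^{-2}dx'$. These terms sum to $O(r^2)$. Since $W^2\lesssim1+\sum_jW_j^2$, we conclude that $W^2\in\KK(\R^4)$.

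For $n>4$, regard $u$ and $W$ as functions of the first four variables. Integrating the Newtonian kernel in the remaining variables shows that $W^2\in\KK(\R^n)$.
\end{proof}

\end{document}
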